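\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\chz}{c_{\mathrm{HZ}}}
\newcommand{\sfr}{\mathfrak{s}}

\newtheorem{theo}{Theorem}[section]
\newtheorem*{theom}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{prob}[theo]{Problem}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\newtheorem{expl}[theo]{Example}

\begin{document}

\title[Almost existence in cotangent bundles of surfaces]{Almost existence of periodic orbits \\ in cotangent bundles of surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a proper Hamiltonian on the cotangent bundle of a closed hyperbolic surface has a periodic orbit on almost every energy level, with or without a magnetic term. This follows from a purely topological criterion for the finiteness of the Hofer--Zehnder capacity of a compact exact symplectic $4$-manifold. The criterion also gives almost existence near every rational homology sphere in every symplectic $4$-manifold.
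\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Periodic orbits, existence and almost existence}

A compact regular energy level of a Hamiltonian need not carry a periodic orbit. In $\RR^{2n}$ such levels are nevertheless exceptional: H.~Hofer and E.~Zehnder \cite{HZ} and M.~Struwe \cite{Str} showed that the corresponding energies form a set of measure zero. A symplectic manifold $M$ is said to have the \textit{almost existence property} if the same holds there: for every smooth proper $H:M\to\RR$ and almost every $c\in H(M)$, the level $H^{-1}(c)$ carries a non-constant periodic orbit.

The usual way to get this property is to prove that bounded open sets have finite \textit{Hofer--Zehnder capacity} $\chz$, whose definition is recalled in section \ref{section capacity}. Since the work of Hofer and C.~Viterbo \cite{HV92}, most upper bounds for $\chz$ come from holomorphic curves passing through every point.

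\begin{expl}
Some assumption is needed. Zehnder \cite{Zeh} observed that for an irrational linear symplectic form on $T^4$, none of the parallel tori $T^3\times\{c\}$ carries a closed characteristic. M.~Usher \cite{Ush} found the same behaviour in many closed symplectic manifolds, including K3 surfaces.
\end{expl}

In dimension four more is known for special levels. C.H.~Taubes \cite{Tau07} proved that a level of contact type always has a periodic orbit, and M.~Hutchings and Taubes \cite{HT} treated stable levels which are not torus bundles. A general level is neither, and cannot be approximated by levels of contact type. For general levels, J.~Fish and Hofer \cite{FH} derived almost existence from neck stretching of holomorphic curves, and R.~Prasad \cite{Pra} obtained refinements in $\RR^4$. These methods need an ambient manifold which supplies the curves.

\subsection{The problem for cotangent bundles}

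Let $N$ be a closed manifold. Whether $T^*N$ has the almost existence property is an old question. Levels which enclose the zero section were dealt with by Hofer and Viterbo \cite{HV88}. Fibrewise convex Hamiltonians were treated by G.~Contreras \cite{Con}, and by L.~Asselle and G.~Benedetti \cite{AB} in the presence of a magnetic term. For arbitrary Hamiltonians, the known results put topological assumptions on $N$: a circle action with non-contractible orbits for K.~Irie \cite{Iri}, a non-trivial Hurewicz map in degree two for P.~Albers, U.~Frauenfelder and A.~Oancea \cite{AFO}, or rational inessentiality for Frauenfelder and A.~Pajitnov \cite{FP}. See also \cite{BDHO}.

The simplest manifolds which escape all of these are the orientable surfaces of genus $g\geqslant 2$. They are singled out by J.~Bimmermann in the problem list \cite{List}, where she asks whether the disc bundle $D^*N$ has finite capacity, and explains why the usual tools fail. Symplectic homology gives no bound. Moreover, the zero section is Lagrangian with self-intersection $2g-2>0$, so $D^*N$ embeds symplectically in no closed manifold with $b^+=1$, and in particular in no ruled surface.

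We settle the almost existence problem in this case.

\begin{theom}[\ref{theorem cotangent}]
Let $N$ be a closed surface with $\chi(N)\neq 0$, and let $\omega$ be any symplectic form on the manifold $T^*N$, for instance the standard form or a magnetic one. Then $(T^*N,\omega)$ has the almost existence property.
\end{theom}

\begin{rem}
We do not decide whether $\chz(D^*N)$ itself is finite. We prove finiteness for every compact domain of $T^*N$ which does not carry the class of the zero section, see Theorem \ref{theorem domains}. This is enough for almost existence.
\end{rem}

\subsection{Main results}

The above theorem is a consequence of the following criterion. It asks for no convexity of the boundary, and the embedding in the statement is only smooth.

\begin{theom}[\ref{theorem main}]
Let $(U,\omega)$ be a compact symplectic $4$-manifold with boundary, with $\omega$ exact. Assume that $U$ has an orientation-preserving smooth embedding into a closed connected oriented $4$-manifold $X$ with $b^+(X)\leqslant 1$, such that $H_2(U;\RR)\to H_2(X;\RR)$ is zero. Then $\chz(U,\omega)<\infty$.
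\end{theom}

Applied to a collar, it gives a statement in which the ambient symplectic manifold plays no role. We call a closed oriented $4$-manifold \textit{definite} if $b^+=0$ or $b^-=0$.

\begin{theom}[\ref{theorem hypersurface}]
Let $Y$ be a compact component of a regular level $H^{-1}(c_0)$ in a symplectic $4$-manifold $(M,\omega)$. Assume that $\omega|_Y$ is exact and that $Y$ embeds smoothly in a closed definite $4$-manifold. Then $H^{-1}(c)$ carries a non-constant periodic orbit for almost every $c$ close to $c_0$. Both assumptions hold if $Y$ is a rational homology sphere.
\end{theom}

For instance, if $v$ is a nowhere zero divergence-free vector field on a rational homology $3$-sphere, then $v+s\,\mathrm{curl}\,v$ has a closed orbit for almost every small $s$. See Corollary \ref{corollary curl}.

\subsection{Method and related work}

Since no suitable closed symplectic manifold is available, we embed $U$ in a closed \textit{near-symplectic} one, where the $2$-form is allowed to vanish along circles. When $b^+=1$, wall-crossing for the Seiberg--Witten invariants gives holomorphic curves through every point. These curves may end on the zero circles, but they still have to leave $U$, which is all that a capacity bound requires.

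The existence of holomorphic curves in the near-symplectic setting is due to Taubes \cite{Tau99}. We use the version with point constraints proved by C.~Gerig \cite{Ger1,Ger2}. The passage from curves to orbits is the neck stretching argument of \cite{HV92,FH}. It was combined with Seiberg--Witten theory, for contact type hypersurfaces of closed symplectic manifolds, by W.~Chen \cite{Che}.

The new step is the embedding statement, Theorem \ref{theorem embedding}. D.~Gay and R.~Kirby \cite{GK} build near-symplectic forms by gluing pieces along contact boundaries, which we do not have. Instead, we extend $\omega$ to a closed form whose square is almost non-negative, choose a metric for which this form is almost self-dual, and correct it by Hodge theory. The extension uses peak sections in the manner of S.K.~Donaldson \cite{Don} and an averaging trick of R.~Hardt and F.-H.~Lin \cite{HL}.

\subsection{Plan of the paper}

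The second section collects definitions and states the results that we quote. The third one solves the extension problem and proves the embedding statement. The fourth one deduces the finiteness criterion. The fifth one contains the applications, and we close with examples showing the role of the assumptions. The neck stretching argument is given in the appendix.

\section{Near-symplectic toolbox}

\subsection{Capacity and holomorphic curves}
\label{section capacity}

The Hamiltonian vector field of $H$ is defined by $\omega(\cdot,X_H)=dH$.

\begin{defi}
Let $(U,\omega)$ be a symplectic manifold, possibly with boundary. A smooth function $H\geqslant 0$ with compact support in $\mathrm{int}\,U$ is \textit{admissible} if it is equal to its maximum on a non-empty open set, and has no non-constant periodic orbit of period at most $1$. The capacity $\chz(U,\omega)$ is the supremum of $\max H$ over admissible functions.
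\end{defi}

We use the following form of the almost existence theorem, in which the hypersurface need not bound.

\begin{theo}[Macarini--Schlenk \cite{MS}]
\label{theorem MS}
Let $Y$ be a closed manifold and $\omega$ a symplectic form on $(-\varepsilon,\varepsilon)\times Y$ with finite Hofer--Zehnder capacity. Then $\{s\}\times Y$ carries a closed characteristic for almost every $s$.
\end{theo}

Let $J$ be an $\omega$-compatible almost complex structure on $U$. By a \textit{$J$-curve} in $U$ we mean a proper non-constant $J$-holomorphic map $u:\Sigma\to\mathrm{int}\,U$, where $\Sigma$ is a connected Riemann surface without boundary. Its \textit{area} is $\int_\Sigma u^*\omega$. No bound is put on the topology of $\Sigma$. The following is proved in the appendix.

\begin{prop}
\label{proposition curves to orbits}
Let $(U,\omega)$ be a compact exact symplectic $4$-manifold with boundary, and let $\Lambda>0$. Assume that for every compatible $J$ and every $p\in\mathrm{int}\,U$, there is a $J$-curve through $p$ of area at most $\Lambda$. Then $\chz(U,\omega)\leqslant\Lambda$.
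\end{prop}

We also need Gromov compactness in the sense of currents. If compatible structures $J_i$ converge smoothly to $J$, and if there are $J_i$-curves through $p$ of area at most $\Lambda$, then there is a $J$-curve through $p$ of area at most $\Lambda$. Indeed, a subsequence converges to a positive integral $(1,1)$-cycle in $\mathrm{int}\,U$ by the Federer--Fleming theorem. Its support contains $p$ by monotonicity, and such a cycle is a locally finite sum of $J$-curves by \cite{RT}.

\subsection{Near-symplectic forms}

In the rest of this section, $X$ is a closed connected oriented $4$-manifold with $b^+(X)=1$.

\begin{defi}
A closed $2$-form $\Omega$ on $X$ is \textit{near-symplectic} if it is self-dual for some metric, and transverse to the zero section of $\Lambda^+$.
\end{defi}

The zero set $Z$ of $\Omega$ is then a union of circles, and $\Omega$ is symplectic on $X\setminus Z$. An equivalent definition which does not mention a metric is given in \cite{ADK}. The derivative of $\Omega$ splits the normal bundle of each circle into a line bundle and a plane bundle. The circle is \textit{untwisted} if this line bundle is trivial. We use the following facts.

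\begin{enumerate}
\item[(N1)] For a $C^\infty$-dense set of metrics on $X$, the non-zero self-dual harmonic forms are near-symplectic (K.~Honda \cite{Hon}).
\item[(N2)] Given an embedded arc which joins two distinct zero circles, is not tangent to them and is otherwise disjoint from $Z$, one can change $\Omega$ in an arbitrarily small neighbourhood of the arc into a near-symplectic form for which the two circles are merged into one (K.~Luttinger, see T.~Perutz \cite{Per}).
\item[(N3)] The number of untwisted circles has the parity of $1+b_1(X)+b^+(X)$ (R.~Gompf, see \cite{Per}).
\end{enumerate}

\subsection{Seiberg--Witten invariants and curve counts}

Let $\Omega$ be near-symplectic. Put $b=b_1(X)$ and let $\gamma_1,\dots,\gamma_b$ be disjoint loops in $X\setminus Z$ forming a basis of $H_1(X;\ZZ)$ modulo torsion. For a spin$^c$ structure $\sfr$, the integer
$$d(\sfr)=\tfrac14\left(c_1(\sfr)^2-2\chi(X)-3\sigma(X)\right)$$
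has the parity of $b$. When $d(\sfr)\geqslant b$, let $SW^\Omega(\sfr)\in\ZZ/2$ be the Seiberg--Witten invariant with insertion of the $b$ loops and of $(d(\sfr)-b)/2$ point classes. It is computed in Taubes' chamber, given by perturbing the equations by a large multiple of $\Omega$.

\begin{lem}
\label{lemma wall}
Among the spin$^c$ structures with $d(\sfr)\geqslant b$ and $c_1(\sfr)\cdot[\Omega]>0$, all but finitely many satisfy $SW^\Omega(\sfr)=1$.
\end{lem}

\begin{proof}
Fix a metric for which $\Omega$ is self-dual. For small perturbations, only finitely many $\sfr$ with $d(\sfr)\geqslant 0$ have solutions \cite{Wit}. If $c_1(\sfr)\cdot[\Omega]>0$, small perturbations and Taubes' chamber lie on opposite sides of the wall. By the wall-crossing formula \cite{LL,OT}, the invariant with insertion of a full basis of $H_1$ changes by $\pm 1$ across the wall.
\end{proof}

The next statement is the part of Gerig's theorem that we need.

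\begin{theo}[Gerig \cite{Ger1,Ger2}]
\label{theorem Gerig}
Assume that all zero circles of $\Omega$ are untwisted. Let $\sfr$ satisfy $d(\sfr)\geqslant b$, and $c_1(\sfr)\cdot E\geqslant -1$ for every $E\in H_2(X;\ZZ)$ with $E^2=-1$ and $[\Omega]\cdot E>0$. After a modification of $\Omega$ near $Z$, there is a tubular neighbourhood $\mathcal{N}$ of $Z$ with the following properties. Both the modification and $\mathcal{N}$ can be confined to any given neighbourhood of $Z$.
\begin{enumerate}
\item The manifold $X_0=X\setminus\mathcal{N}$ has concave boundary, with a contact form $\lambda_0$ such that $d\lambda_0=\Omega|_{\partial X_0}$, and $\sfr$ determines a class $A\in H_2(X_0,\partial X_0;\ZZ)$.
\item Choose $(d(\sfr)-b)/2$ distinct points in $\mathrm{int}\,X_0$, away from the loops. Choose a generic almost complex structure on the completion of $X_0$, compatible with $\Omega$ on $X_0$ and cylindrical on the ends. Then $SW^\Omega(\sfr)$ is, modulo $2$, a weighted count of holomorphic currents of class $A$, asymptotic to Reeb orbits, which meet the loops and pass through the points.
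\end{enumerate}
\end{theo}

\begin{rem}
Gerig's assumption is that $A\cdot E\geqslant -1$ whenever $E$ is the class of a symplectic sphere of square $-1$ in $X_0$. It follows from ours, since for such a sphere $2A\cdot E=c_1(\sfr)\cdot E-1$.
\end{rem}

\section{Extension problem and embedding}

\subsection{The problem}

Throughout this section, $X$ is a closed connected oriented $4$-manifold with $b^+(X)=1$, and $U\subset X$ is a compact submanifold of codimension $0$. It carries an exact symplectic form $\omega=d\mu$ inducing the orientation of $X$. We assume that
\begin{equation}
\label{assumption}
X\setminus U\text{ is connected, and }H^2(X;\RR)\to H^2(U;\RR)\text{ is zero.}
\end{equation}

\begin{prob}
Find a near-symplectic form $\Omega$ on $X$ and a symplectic embedding of $(U,\omega)$ into $(X,\Omega)$.
\end{prob}

We first solve an approximate version, in which we only ask that $\Omega\wedge\Omega$ be almost non-negative. For a $4$-form $\nu$ on $X$, we write $\nu_-=\max(-\nu,0)$ for its negative part.

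\subsection{Almost non-negative extensions}

Let $\alpha=\mathrm{Im}\sum_j\bar z_j\,dz_j$ be the standard contact form on the unit sphere of $\CC^n$. The kernel of $d\alpha$ at $z$ is spanned by $iz$. The first lemma approximates any $1$-form on a $3$-manifold by a small multiple of a pull-back of $\alpha$.

\begin{lem}
\label{lemma sphere}
Let $Y$ be a closed Riemannian $3$-manifold, $\mu_0$ a $1$-form on $Y$, and $\varepsilon>0$. There are $k>0$ and a smooth map $f:Y\to S^3\subset\CC^2$ such that $\mu_1=\frac1kf^*\alpha$ satisfies
$$\int_Y|\mu_1-\mu_0|\,\bigl(|d\mu_0|+|d\mu_1|\bigr)<\varepsilon.$$
\end{lem}

\begin{proof}
Let $k$ be large and $h=k^{-1/2}$. Constants $C$ do not depend on $k$. On complex valued functions, consider the unitary connection $\nabla=d-ik\mu_0$.

Let $\{y_j\}$ be a maximal $h$-separated subset of $Y$. Choose cut-off functions $\chi_j$ equal to $1$ on $B(y_j,h)$, supported in $B(y_j,2h)$, with $|d\chi_j|\leqslant C/h$. Let $\varphi_j$ be the linear function in normal coordinates at $y_j$ such that $d\varphi_j=\mu_0$ at $y_j$. Then $|d\varphi_j-\mu_0|\leqslant Ch$ on $B(y_j,2h)$, and therefore
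$$|\nabla(\chi_je^{ik\varphi_j})|\leqslant C(h^{-1}+kh)\leqslant C\sqrt k.$$
Each ball $B(y_j,2h)$ meets a bounded number of the others. We can thus split the indices into $m$ classes, with $m$ independent of $k$, so that the balls in each class are disjoint. Summing the functions $\chi_je^{ik\varphi_j}$ over each class gives $s:Y\to\CC^m$ with
$$|s|\geqslant 1,\qquad|\nabla s|\leqslant C\sqrt k.$$

Let $P$ range over the unit ball of $\mathrm{Hom}(\CC^m,\CC^2)$. The condition $Ps(y)=0$ has real codimension $4$ and $\dim Y=3$, so $Ps$ is nowhere zero for almost every $P$. Since $|w|^{-3}$ is locally integrable on $\CC^2$, one has $\int|Pv|^{-3}dP\leqslant C$ for every $v$ with $|v|\geqslant 1$. By Fubini's theorem, we can choose $P$ such that $Ps$ is nowhere zero and $\int_Y|Ps|^{-3}\leqslant C$. Put $f=Ps/|Ps|$. Then $|\nabla f|\leqslant|\nabla s|/|Ps|$, and so
$$\|\nabla f\|_{L^3}\leqslant C\sqrt k.$$

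We have $\mathrm{Im}\sum\bar f_j\nabla f_j=f^*\alpha-k\mu_0$, hence $|\mu_1-\mu_0|\leqslant|\nabla f|/k$. Moreover, $\nabla f$ and $df$ differ by a multiple of $if$, which lies in the kernel of $d\alpha$. Hence $f^*d\alpha=d\alpha(\nabla f,\nabla f)$ and $|d\mu_1|\leqslant C|\nabla f|^2/k$. The integral in the statement is thus at most
$$C\left(k^{-1}\|\nabla f\|_{L^1}+k^{-2}\|\nabla f\|_{L^3}^3\right)\leqslant Ck^{-1/2}.\qedhere$$
\end{proof}

\begin{prop}
\label{proposition extension}
For every compact $K\subset\mathrm{int}\,U$ and every $\varepsilon>0$, there is a closed $2$-form $\Theta$ on $X$, equal to $\omega$ on $K$, such that $\int_X(\Theta\wedge\Theta)_-<\varepsilon$.
\end{prop}

\begin{proof}
Let $Y=\partial U$. Choose a collar $[-1,1]\times Y$ which meets $U$ in $[-1,0]\times Y$ and is disjoint from $K$. Let $Q$ be the closure of the complement of $U\cup([0,1]\times Y)$. It is connected by \eqref{assumption}. Let $\mu_0$ be the pull-back of $\mu$ to $Y$, and take $k,f,\mu_1$ as in Lemma \ref{lemma sphere}. We define $\Theta$ on three pieces.

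\medskip
\textit{On $U$.} Let $\tau:[-1,0]\to[-1,0]$ be smooth and non-decreasing, equal to the identity near $-1$ and to $0$ near $0$. Let $r:U\to U$ be given by $(t,y)\mapsto(\tau(t),y)$ on the collar, and by the identity elsewhere. Put $\Theta=r^*\omega$. Then $\Theta\wedge\Theta\geqslant 0$, and $\Theta=d\mu_0$ near $\partial U$.

\medskip
\textit{On $[0,1]\times Y$.} Let $\chi$ be non-decreasing, equal to $0$ near $0$ and to $1$ near $1$. Put $\Theta=d\bigl(\mu_0+\chi(t)(\mu_1-\mu_0)\bigr)$. Then
$$\Theta\wedge\Theta=2\chi'(t)\,dt\wedge(\mu_1-\mu_0)\wedge\bigl((1-\chi)d\mu_0+\chi\,d\mu_1\bigr).$$
By Lemma \ref{lemma sphere}, we may assume that the integral of $|\Theta\wedge\Theta|$ over this piece is less than $\varepsilon$. From now on $k$ and $f$ are fixed.

\medskip
\textit{On $Q$.} Since $b^+(X)>0$, there are integral classes of positive square. By \eqref{assumption}, a multiple of such a class vanishes on $U$. So there are complex line bundles $L$ on $X$, trivialized on a neighbourhood of $X\setminus\mathrm{int}\,Q$, with $c_1(L)^2$ arbitrarily large.

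Extend $f$ to a section $(s_0,s_1)$ of $L\oplus L$ over $Q$, independent of $t$ near $\partial Q$ and transverse to zero. Its signed number of zeros is $c_1(L)^2+e$, where $e$ depends only on $f$. Indeed, extend $f$ over $X\setminus Q$ as a map to $\CC^2$, and recall that the Euler number of $L\oplus L$ is $c_1(L)^2$. Choose $L$ such that this signed number is positive. As $Q$ is connected, zeros of opposite signs can be cancelled in pairs, and we may assume that all the zeros are positive.

Near each zero, in a local trivialization of $L$, the map $x=(s_0,s_1)$ is an orientation-preserving chart onto a ball $\{|x|<2\delta\}$ of $\CC^2$. Define a third section of $L$ by $s_2=\rho(|x|)$ in these charts and by $0$ elsewhere. Here $\rho$ is smooth and non-increasing, equal to $1$ near $0$, and positive exactly on $[0,\delta)$. We get a smooth map
$$F=[s_0:s_1:s_2]:Q\longrightarrow\CC P^2.$$
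Where $s_2\neq 0$, it is given in an affine chart by $x\mapsto x/\rho(|x|)$, which preserves the orientation. The rest of $Q$ is mapped into a line. Hence the Jacobian of $F$ is everywhere non-negative.

Normalize the Fubini--Study form $\omega_{FS}$ so that it lifts to $d\alpha$ on $S^5$, and put $\Theta=\frac1kF^*\omega_{FS}$. Then $\Theta\wedge\Theta\geqslant 0$ on $Q$, and $\Theta=d\mu_1$ near $\partial Q$. The three pieces fit together smoothly.
\end{proof}

\subsection{Embedding statement}

We now turn almost non-negativity into almost self-duality. Recall that in dimension $4$, the splitting $\Theta=\Theta^++\Theta^-$ and the $L^2$ norm of $2$-forms depend only on the conformal class of the metric.

\begin{lem}
\label{lemma metric}
Let $\Theta$ be a $2$-form and $g_0$ a metric on $X$. Assume that on a subset $K$ one has $g_0=\Theta(\cdot,J\cdot)$ for an almost complex structure $J$. Then there are metrics $g_\delta$, conformal to $g_0$ on $K$, such that
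$$\|\Theta^-\|^2_{L^2(g_\delta)}\longrightarrow\int_X(\Theta\wedge\Theta)_-\quad\text{as }\delta\to 0.$$
\end{lem}

\begin{proof}
Write $\Theta=g_0(B\,\cdot,\cdot)$, and for $\delta>0$ put $g_\delta=g_0\bigl((B^*B+\delta)^{1/2}\cdot,\cdot\bigr)$. This is a smooth metric, equal to $\sqrt{1+\delta}\,g_0$ on $K$.

At a given point, there is an oriented $g_0$-orthonormal coframe in which $\Theta=x\,e^{12}+y\,e^{34}$, so that $\Theta\wedge\Theta=2xy\,e^{1234}$. With $x_\delta=\sqrt{x^2+\delta}$ and $y_\delta=\sqrt{y^2+\delta}$, one has
$$|\Theta^-|^2_{g_\delta}\,\mathrm{vol}_{g_\delta}=\frac12\left(\frac{x}{x_\delta}-\frac{y}{y_\delta}\right)^2x_\delta y_\delta\;e^{1234}.$$
The coefficient is at most $2x_\delta y_\delta$. It tends to $2|xy|$ if $xy<0$, and to $0$ if $xy\geqslant 0$. We conclude by dominated convergence.
\end{proof}

\begin{theo}
\label{theorem embedding}
Under assumption \eqref{assumption}, there are a near-symplectic form $\Omega$ on $X$ and an embedding $\phi:U\to X$, isotopic to the inclusion, such that $\phi^*\Omega=\omega$. If $b_1(X)$ is odd, the zero set of $\Omega$ can be taken to be a single untwisted circle.
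\end{theo}

\begin{proof}
Extend $\mu$ to a neighbourhood of $U$. Adding thin collars, we get domains $U\subset U_1\subset U_2\subset U_3$, each contained in the interior of the next one, on which $\omega=d\mu$ is symplectic and which satisfy \eqref{assumption}. Fix a metric $g_0$ on $X$ which is of the form $\omega(\cdot,J\cdot)$ on $U_2$.

Let $\varepsilon>0$. Apply Proposition \ref{proposition extension} to $U_3$ with $K=U_2$, and then Lemma \ref{lemma metric}. We get a closed form $\Theta$ and a metric $g$ such that $\|\Theta^-\|^2_{L^2(g)}<\varepsilon$. On $U_2$, the form is equal to $\omega$ and the metric is conformal to $g_0$.

Write the Hodge decomposition as $\Theta=h^++h^-+d\beta$, where $h^\pm$ are harmonic, respectively self-dual and anti-self-dual. The sum $\Theta^-=h^-+d^-\beta$ is orthogonal. Since $\int_Xd\beta\wedge d\beta=0$, we have $\|d\beta\|^2=2\|d^-\beta\|^2$. Therefore
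$$\|\Theta-h^+\|^2_{L^2(g)}=\|h^-\|^2+2\|d^-\beta\|^2\leqslant 2\|\Theta^-\|^2<2\varepsilon.$$
On $U_2$, the form $\omega-h^+$ is closed and self-dual for the fixed metric $g_0$, hence harmonic, and its $L^2(g_0)$ norm is less than $\sqrt{2\varepsilon}$. By interior elliptic estimates, $h^+$ tends to $\omega$ in $C^\infty(U_1)$ as $\varepsilon\to 0$. In particular $h^+\neq 0$ for small $\varepsilon$.

The self-dual harmonic part of a cohomology class depends continuously on the metric. By (N1), there are thus near-symplectic forms $\Omega$ on $X$ which are arbitrarily close to $\omega$ in $C^\infty(U_1)$.

By \eqref{assumption}, the form $\Omega-\omega$ is exact on $U_1$. Exact forms are a closed subspace of the smooth forms on $U_1$, so by the open mapping theorem $\Omega-\omega=d\eta$ with $\eta$ small. The forms $\omega_t=\omega+t\,d\eta$ are symplectic on $U_1$ for $t\in[0,1]$. The vector field $V_t$ defined by $\iota_{V_t}\omega_t=-\eta$ is small, so its flow is defined on $U$ up to time $1$. By Moser's argument, the time-one map $\phi$ satisfies $\phi^*\Omega=\omega$.

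The zero circles of $\Omega$ lie in the open set $X\setminus\phi(U)$, which is connected. If $b_1(X)$ is odd, there is at least one circle by (N3). Using (N2) along arcs in $X\setminus\phi(U)$, we merge them into a single circle without changing $\Omega$ on $\phi(U)$. By (N3) again, this circle is untwisted.
\end{proof}

\section{Finiteness of the capacity}

\subsection{Curves through every point}

We first choose a spin$^c$ structure to which Theorem \ref{theorem Gerig} applies, and which leaves room for a point constraint.

\begin{lem}
\label{lemma spinc}
Let $\Omega$ be a near-symplectic form on a closed connected $X$ with $b^+(X)=1$. There is $\sfr$ such that $d(\sfr)\geqslant b_1(X)+2$, $SW^\Omega(\sfr)=1$, and $c_1(\sfr)\cdot E\geqslant 0$ for every $E\in H_2(X;\ZZ)$ with $E^2=-1$ and $[\Omega]\cdot E>0$.
\end{lem}

\begin{proof}
We identify $H_2$ with $H^2$ and work modulo torsion. The classes $c_1(\sfr)$ form a coset of $2H^2(X;\ZZ)$. So there are $\sfr_j$ whose classes $c_j$ stay at bounded distance from $j[\Omega]$. Since $[\Omega]^2>0$, we have $d(\sfr_j)\to\infty$ and $c_j\cdot[\Omega]\to\infty$. By Lemma \ref{lemma wall}, $SW^\Omega(\sfr_j)=1$ for large $j$.

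Assume that for infinitely many $j$ there is a class $E_j$ as in the statement with $c_j\cdot E_j<0$. Then $E_j$ is orthogonal to a point $x_j$ of the segment between $[\Omega]$ and $c_j/j$. As $x_j\to[\Omega]$ and $b^+=1$, the intersection form is negative definite on $x_j^\perp$, uniformly for large $j$. Since $E_j^2=-1$, the classes $E_j$ are bounded, and infinitely many of them are equal to the same class $E$. But $c_j\cdot E/j\to[\Omega]\cdot E>0$, a contradiction.
\end{proof}

\begin{prop}
\label{proposition curves}
Let $\Omega$ be a near-symplectic form on a closed connected $X$ with $b^+(X)=1$, whose zero circles are untwisted. Let $U\subset X\setminus Z$ be a compact submanifold of codimension $0$. There is $\Lambda$ such that for every $\Omega$-compatible $J$ on $U$ and every $p\in\mathrm{int}\,U$, there is a $J$-curve in $U$ through $p$ of area at most $\Lambda$.
\end{prop}

\begin{proof}
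Take $\sfr$ as in Lemma \ref{lemma spinc} and apply Theorem \ref{theorem Gerig} in a neighbourhood of $Z$ whose closure is disjoint from $U$. The pair $(\Omega,\lambda_0)$ defines a class in $H^2(X_0,\partial X_0;\RR)$. Let $\Lambda$ be its value on $A$. This number depends neither on $J$ nor on $p$.

Extend $J$ to the completion of $X_0$, cylindrically on the ends, and approximate it by generic structures $J_i$. There is at least one point constraint, and we put it at $p$, after moving the loops away from $p$ if necessary. Since $SW^\Omega(\sfr)\neq 0$, there is a $J_i$-holomorphic current $C_i$ of class $A$ through $p$. By definition of $\Lambda$,
$$\Lambda=\int_{C_i\cap X_0}\Omega-\int_{\partial(C_i\cap X_0)}\lambda_0.$$
The boundary of $X_0$ is concave and $J_i$ is cylindrical on the ends, so $\lambda_0$ is non-positive on the oriented boundary of $C_i\cap X_0$. Hence $C_i\cap X_0$ has area at most $\Lambda$.

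In particular, there is a $J_i$-curve in $U$ through $p$ of area at most $\Lambda$. We conclude by the compactness statement of section \ref{section capacity}.
\end{proof}

\subsection{Main result}

\begin{theo}
\label{theorem main}
Let $(U,\omega)$ be a compact symplectic $4$-manifold with boundary, with $\omega$ exact. Assume that $U$ has an orientation-preserving smooth embedding into a closed connected oriented $4$-manifold $X$ with $b^+(X)\leqslant 1$, such that $H_2(U;\RR)\to H_2(X;\RR)$ is zero. Then $\chz(U,\omega)<\infty$.
\end{theo}

\begin{proof}
We first modify $X$ away from $U$. If $b^+(X)=0$, take the connected sum with $\CC P^2$. Next, removing two balls from $X\setminus U$ and gluing in $S^3\times[0,1]$ in an orientable way increases $b_1$ by one, and changes neither $H_2$ nor the intersection form. After finitely many such operations, $X\setminus U$ is connected and $b_1(X)$ is odd. The map $H_2(U;\RR)\to H_2(X;\RR)$ is still zero, so \eqref{assumption} holds by duality.

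By Theorem \ref{theorem embedding}, $(U,\omega)$ embeds symplectically into $(X,\Omega)$, where $\Omega$ is near-symplectic with a single untwisted zero circle. Proposition \ref{proposition curves} provides curves of area at most $\Lambda$ through every point of $U$, for every compatible $J$. Proposition \ref{proposition curves to orbits} then gives $\chz(U,\omega)\leqslant\Lambda$.
\end{proof}

\section{Consequences for periodic orbits}

We use the following observation twice. If $Y$ is a closed oriented hypersurface of an oriented $4$-manifold, every class coming from $H_2(Y;\RR)$ has self-intersection zero, since $Y$ can be pushed off itself.

\subsection{Cotangent bundles of surfaces}

\begin{theo}
\label{theorem domains}
Let $N$ be a closed connected orientable surface, and $\omega$ any symplectic form on $T^*N$. Let $U\subset T^*N$ be a compact submanifold of codimension $0$ such that $H_2(U;\RR)\to H_2(T^*N;\RR)$ is zero. Then $\chz(U,\omega)<\infty$.
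\end{theo}

\begin{proof}
The assumption implies that $\omega|_U$ is exact. Let $X$ be the $S^2$-bundle over $N$ obtained by adding a point to each fibre, oriented by $\omega\wedge\omega$. It has $b_2=2$, and the class of a fibre is non-zero with square zero. Hence $b^+(X)=1$, and Theorem \ref{theorem main} applies.
\end{proof}

\begin{theo}
\label{theorem cotangent}
Let $N$ be a closed connected surface with $\chi(N)\neq 0$, and let $\omega$ be any symplectic form on $T^*N$. Then $(T^*N,\omega)$ has the almost existence property.
\end{theo}

\begin{proof}
Periodic orbits in a finite cover project to periodic orbits, so we may assume that $N$ is orientable. Let $H$ be proper and let $c_0\in H(T^*N)$ be a regular value. For small $\varepsilon$, the domain $U=H^{-1}([c_0-\varepsilon,c_0+\varepsilon])$ is a collar of $Y=H^{-1}(c_0)$, foliated by levels of $H$.

The space $H_2(T^*N;\RR)$ is spanned by the zero section, whose self-intersection is $\pm\chi(N)\neq 0$. By the above observation, $H_2(U;\RR)\to H_2(T^*N;\RR)$ is zero. Thus $\chz(U,\omega)$ is finite by Theorem \ref{theorem domains}. By Theorem \ref{theorem MS}, almost every level in $U$ carries a periodic orbit.

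The regular values in $H(T^*N)$ are covered by countably many such intervals, and the critical values have measure zero.
\end{proof}

\subsection{Hypersurfaces in arbitrary symplectic $4$-manifolds}

\begin{theo}
\label{theorem hypersurface}
Let $Y$ be a compact component of a regular level $H^{-1}(c_0)$ in a symplectic $4$-manifold $(M,\omega)$. Assume that $\omega|_Y$ is exact and that $Y$ embeds smoothly in a closed definite $4$-manifold. Then $H^{-1}(c)$ carries a non-constant periodic orbit for almost every $c$ close to $c_0$. Both assumptions hold if $Y$ is a rational homology sphere.
\end{theo}

\begin{proof}
Let $U=[-\varepsilon,\varepsilon]\times Y$ be a collar of $Y$ in $M$, foliated by components of levels. The form $\omega$ is exact on $U$. Let $X$ be the definite manifold, which we take connected and oriented so that $b^+(X)=0$. A tubular neighbourhood of $Y$ in $X$ gives an embedding of $U$. It preserves the orientation, after reversing the interval if necessary.

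The classes coming from $H_2(U;\RR)$ have square zero, so they vanish in $X$. Theorems \ref{theorem main} and \ref{theorem MS} give the result.

If $Y$ is a rational homology sphere, every closed $2$-form on $Y$ is exact, and $S^1\times Y$ has $b_2=0$.
\end{proof}

\begin{coro}
\label{corollary curl}
Let $Y$ be an oriented Riemannian rational homology $3$-sphere, and $v$ a nowhere zero divergence-free vector field on $Y$. Then $v+s\,\mathrm{curl}\,v$ has a closed orbit for almost every $s$ close to $0$. In particular, the fields having a closed orbit are $C^\infty$-dense among nowhere zero divergence-free fields on $Y$.
\end{coro}

\begin{proof}
On $\RR\times Y$, consider the closed form $\omega=\iota_v\mathrm{vol}+d(s\,v^\flat)$. Along $s=0$ one has $\omega\wedge\omega=2|v|^2ds\wedge\mathrm{vol}$, so $\omega$ is symplectic for small $s$. Its restriction to $\{s\}\times Y$ is $\iota_{v+s\,\mathrm{curl}\,v}\mathrm{vol}$, whose kernel is spanned by $v+s\,\mathrm{curl}\,v$. Apply Theorem \ref{theorem hypersurface} with $H=s$.
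\end{proof}

\section{Examples and limits of the method}

\begin{expl}
The word ``almost'' cannot be removed from Theorem \ref{theorem cotangent}. On a hyperbolic surface with a constant magnetic field, one level of the kinetic energy carries the horocycle flow, which has no periodic orbit \cite{Gin}. Nor can the orbits be required to be contractible, as the geodesic flow of a hyperbolic metric shows.
\end{expl}

\begin{expl}
Taking $X=S^4$ in Theorem \ref{theorem main}, every exact symplectic form on a compact domain of $\RR^4$ has finite capacity, whether or not it is induced by an embedding in the standard $\RR^4$. Exactness is needed here. The manifold $T^3\times[0,1]$ is such a domain, and Zehnder's form on it has infinite capacity.
\end{expl}

\begin{expl}
Let $N$ be orientable of genus at least $2$. Let $F\subset T^*N$ be a properly embedded oriented surface whose intersection number with the zero section is non-zero. It may be knotted, of any genus, and neither symplectic nor Lagrangian. By Theorem \ref{theorem domains}, every compact domain disjoint from $F$ has finite capacity.

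The whole disc bundle with its standard form is out of reach of the method. If $D^*N$ embeds symplectically in a closed near-symplectic $(X,\Omega)$, then $[\Omega]$ and $[N]$ are orthogonal classes of positive square, so $b^+(X)\geqslant 2$. Moreover, our bound $\Lambda$ depends on the domain, and the proof gives no uniform control of it.
\end{expl}

\section*{Appendix: from holomorphic curves to periodic orbits}

We prove Proposition \ref{proposition curves to orbits}. The idea of stretching along many levels at once appears in \cite{FH}. We give a complete argument because our curves come with no bound on their genus.

\begin{proof}[Proof of Proposition \ref{proposition curves to orbits}]
Assume that $H$ is admissible and $\max H>\Lambda$. We construct a non-constant periodic orbit of period at most $1$, which is a contradiction.

\medskip
\textit{Stretching.} By Sard's theorem, there are disjoint closed intervals $I_1,\dots,I_q\subset(0,\max H)$ of regular values, of total length $E>\Lambda$. The set $S=H^{-1}(\bigcup I_j)$ is compact. Choose a vector field $V$ near $S$ with $dH(V)=1$, and put
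$$\lambda=\iota_V\omega,\qquad\xi=\ker dH\cap\ker\lambda,\qquad\omega_\xi=\omega-dH\wedge\lambda.$$
Then $\lambda(X_H)=1$, the splitting $TU=\langle V,X_H\rangle\oplus\xi$ is symplectic, and the kernel of $\omega_\xi$ is $\langle V,X_H\rangle$. Fix a compatible complex structure on $\xi$. Extend it to a structure $J_n$ on $S$ by $J_nV=nX_H$, and then to a compatible structure on $U$. On $S$, we use the $J_n$-invariant metric
$$g_n=da^2+\lambda^2+\omega_\xi(\cdot,J_n\cdot),\qquad a=nH.$$
Its restriction to the levels of $H$ does not depend on $n$.

Call \textit{slab} a set $\{j\leqslant a\leqslant j+1\}$, with $j\in\ZZ$, which is contained in $S$. There are at least $nE-2q$ slabs. The flow of $V$ identifies each slab with the product of $[0,1]$ and one of $q$ closed $3$-manifolds. In these coordinates $\partial_a=V/n$ and $J_n\partial_a=X_H$, and the pairs $(g_n,J_n)$ form a $C^\infty$-precompact family. By the monotonicity lemma, there is thus $c_0>0$, independent of $n$ and of the slab, such that a $J_n$-curve meeting the middle level of a slab has $g_n$-area at least $c_0$ in that slab.

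\medskip
\textit{Choice of a slab.} Let $u_n$ be a $J_n$-curve of area at most $\Lambda$ through a maximum point of $H$. Its domain is not compact, because $\omega$ is exact. Being proper, $u_n$ leaves the support of $H$, and so it meets every level between $0$ and $\max H$.

At an immersed point of $u_n$ in $S$, a unit tangent vector has components of norms $\cos\theta$ in $\langle V,X_H\rangle$ and $\sin\theta$ in $\xi$. The angle $\theta\in[0,\pi/2]$ does not depend on the vector, since the tangent plane and the splitting are $J_n$-invariant. If $dA$ denotes the $g_n$-area form of the curve, then
$$u_n^*(da\wedge\lambda)=\cos^2\theta\,dA,\qquad u_n^*\omega_\xi=\sin^2\theta\,dA,\qquad|\nabla(a\circ u_n)|=\cos\theta.$$
For each slab, let $x$ and $y$ be the integrals of these two forms over the part of the curve lying in it. Since $\omega=\frac1nda\wedge\lambda+\omega_\xi$, the sum of $x+ny$ over all slabs is at most $n\Lambda$. Fix $\kappa$ with $\Lambda/E<\kappa<1$. For large $n$, some slab satisfies
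$$x+ny\leqslant\kappa,\qquad x+y\geqslant c_0.$$
In particular $y\leqslant 1/n$. We now work in this slab.

\medskip
\textit{Choice of a level.} For a regular value $t$ of $a\circ u_n$, the preimage $\Gamma_t$ is a finite union of immersed circles. Orient it as the boundary of $\{a\circ u_n\leqslant t\}$. Then $\lambda$ takes the value $\cos\theta$ on its unit tangent vector. Put $\ell(t)=\int_{\Gamma_t}\lambda$. The mean value of $\ell$ over the slab is $x$.

The form $d\lambda$ is bounded for $g_n$, uniformly in $n$, and $d\lambda(\partial_a,X_H)=O(1/n)$. Hence $|u_n^*d\lambda|\leqslant C(\sin\theta+1/n)\,dA$. By Stokes' theorem and the Cauchy--Schwarz inequality,
$$|\ell(t)-\ell(t')|\leqslant C\left(\sqrt{(x+y)y}+\frac{x+y}{n}\right)=O(n^{-1/2}).$$
So $\ell(t)=x+O(n^{-1/2})$ for all regular values $t$. By the coarea formula, we can choose one with $\int_{\Gamma_t}\sin^2\theta\leqslant 2/n$. Since $\cos\theta\leqslant 1\leqslant\cos\theta+\sin^2\theta$, the length of $\Gamma_t$ is $x+O(n^{-1/2})$. For large $n$ it lies between $c_0/2$ and $1$.

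\medskip
\textit{The limit.} Some component of $\Gamma_t$ has length $L_n\leqslant 1$, and the mean value of $\sin^2\theta$ on it is at most $4/(c_0n)$. Parametrize its image by arc length, as a loop $\gamma_n:\RR/L_n\ZZ\to S$. It lies in a level of $H$, and
$$|\dot\gamma_n-X_H|^2=(1-\cos\theta)^2+\sin^2\theta\leqslant 2\sin^2\theta.$$
Consequently,
\begin{equation}
\label{equation pseudo-orbit}
\frac1{L_n}\int_0^{L_n}|\dot\gamma_n-X_H(\gamma_n)|\longrightarrow 0.
\end{equation}
Pass to a subsequence such that $L_n\to L\leqslant 1$. If $L=0$, a further subsequence of the loops converges to a point $z\in S$. In a chart at $z$ one has $\int\dot\gamma_n=0$, so \eqref{equation pseudo-orbit} gives $X_H(z)=0$. This is impossible on $S$. Thus $L>0$. By the Arzel\`a--Ascoli theorem and \eqref{equation pseudo-orbit}, a subsequence converges to a periodic orbit of $X_H$ in $S$, of period $L\leqslant 1$. It is non-constant since $X_H$ has no zero on $S$.
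\end{proof}

\end{document}
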